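\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Bi-Lipschitz invariance of large multiplicities]
{Bi-Lipschitz invariance of large multiplicities of isolated hypersurface singularities}
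\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the metric version of Zariski's multiplicity conjecture for isolated hypersurface singularities in $\C^n$ of multiplicity at least $2n-1$. The dimension $n$ is arbitrary, and nothing is assumed about the tangent cone.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\section{Introduction}

Consider reduced holomorphic germs $f,g\colon(\C^n,0)\to(\C,0)$, with zero sets $V(f)$ and $V(g)$. The \emph{multiplicity} $m(V(f),0)$ is the order of vanishing of $f$ at $0$. Zariski \cite{Za} asked whether it depends only on the embedded topological type of $V(f)$. Counterexamples with isolated singularities were announced recently \cite{OA}. The following metric version is open.

\begin{enumerate}[leftmargin=0pt]
\item[]{\bf Question \~A1} Does the existence of a bi-Lipschitz homeomorphism $\varphi\colon(\C^n,V(f),0)\to(\C^n,V(g),0)$ force $m(V(f),0)=m(V(g),0)$?
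\end{enumerate}

Comte \cite{Co} gave a positive answer for Lipschitz constants close to $1$. Fernandes and Sampaio \cite{FS} reduced the question to irreducible homogeneous polynomials and settled it for $n=3$. Sampaio \cite{Sa2} settled it when the components of the tangent cone have singular loci of dimension at most two, hence for $n=4$. Multiplicity one and multiplicity two are preserved in every dimension \cite{Sa1,FJS}. In higher codimension, the multiplicity is a bi-Lipschitz invariant of surfaces \cite{BFS}, but not of germs of dimension three or more \cite{BFSV}.

We show that, for isolated singularities in any given dimension, Question \~A1 has a positive answer for all but finitely many multiplicities.

\begin{theorem*}
Suppose that $V(f)\subset\C^n$ has an isolated singularity of multiplicity at least $2n-1$. If $\varphi\colon(\C^n,V(f),0)\to(\C^n,V(g),0)$ is a bi-Lipschitz homeomorphism, then $m(V(f),0)=m(V(g),0)$.
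\end{theorem*}

The tangent cone may be non-reduced and arbitrarily singular. We do not obtain the whole conjecture: non-isolated singularities, and multiplicities between $3$ and $2n-2$, are not covered.

As in \cite{FS}, the multiplicity is detected by a monodromy once a certain Euler characteristic is non-zero. For the complement of the tangent cone this Euler characteristic may vanish. We use instead a perverse sheaf, the limit under rescaling of a generic rank one local system on $\C^n\setminus V(f)$. It decomposes according to the orders of magnitude of $|f|$ and $|g\circ\varphi|$. We prove that the part on which $|g\circ\varphi|/|f|$ is at most its generic size has non-zero Euler characteristic. This rests on a conservation law (Proposition \ref{law}), obtained by descending through all scales to balls in which $V(f)$ is nearly a hyperplane.

The decomposition by the size of $|f|$ is a form of L\^e's polar filtration \cite{Le}, and its pieces are Mellin transforms in the sense of \cite{GL}. The study of a germ through balls of all scales follows \cite{NP,Ha}.

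Section \ref{sec:conic} contains preliminaries on conic sheaves. Section \ref{sec:limit} constructs the limit sheaves. In Section \ref{sec:main} we prove the conservation law and the theorem above (Theorem \ref{main}).

\section{Conic sheaves and lattices}\label{sec:conic}

Fix a non-principal ultrafilter on $\N$. Let $K$ and $R$ be the ultrapowers of $\C$ and of $\C[\lambda^{\pm1}]$. Let $Q$ be the fraction field of $R$, and $w$ the order of vanishing at $\lambda=0$.

A \emph{sheaf} is a bounded, algebraically constructible complex, and \emph{perverse} means perverse after the shift $[n]$; see \cite{BBD,KS}. A sheaf over $R$ with perfect stalks is given by finitely many matrices, so it is an ultraproduct of sheaves over $\C[\lambda^{\pm1}]$. We may therefore treat $R$ as a principal ideal domain. A finitely generated torsion module then has a dimension over $K$, in the ultrapower of $\Z$, and is the sum of its part at $\lambda=1$ and its part away from $\lambda=1$.

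We write $\chi(\F)$ for the function given by the Euler characteristics of the stalks. Integrals are taken with respect to the Euler characteristic, and $A^0\subset\dots\subset A^{n-1}$ denotes a generic flag of affine subspaces of $\C^n$.

\subsection{Conic sheaves}
A sheaf $\F$ on $\C^n$ is \emph{conic} if its cohomology is locally constant on the orbits of $\C^*$. It then has a monodromy $\gamma$, which commutes with all morphisms. We put
$$\chi_\PP(\F)=\int_{\PP^{n-1}}\chi(\F).$$
A conic sheaf over $Q$ has \emph{weight} $p=\alpha/\beta\in\Q$ if the eigenvalues of $\gamma^\beta$ lie in $\lambda^\alpha K^*$. If $p\neq0$, its stalk and costalk at $0$ vanish.

The next lemma extends the Lefschetz number argument of \cite{FS}.

\begin{lemma}\label{rigid}
Let $\psi$ be a bi-Lipschitz homeomorphism of $\C^n$ fixing $0$. Suppose that $\F$ and $\psi_*\F$ are conic sheaves of weights $p$ and $q$, not both zero. Then $\C^n\setminus\{0\}$ has a finite partition, adapted to $\F$, into connected smooth locally closed cones $S$, such that the $\psi(S)$ are cones of the same kind and $\chi(\PP S)=\chi(\PP\psi(S))$.

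If $\chi(\PP S)\ne0$ and $\F|_S\neq0$, then $q=\pm p$, and the eigenvalues of the two monodromies on $\HH^i\F|_S$ are accordingly equal or inverse.
\end{lemma}

\begin{proof}
Bi-Lipschitz maps preserve singular loci of algebraic sets \cite{Sa1}, and homeomorphisms preserve the locus where a sheaf is not locally constant. Removing such loci repeatedly gives the partition. We also make it adapted to the intersection complexes of the closures of its parts. For an irreducible cone $Z$ of dimension $r$, with $IC_Z$ generically in degree $0$, the hard Lefschetz theorem gives
$$\chi_\PP(IC_Z)=\sum_{i<r}(-1)^i(r-i)\dim\HH^i(IC_Z)_0 .$$
The right side is a topological invariant. By induction on the dimension, $\chi(\PP S)=\chi(\PP\psi(S))$.

The two circle actions define central elements $\gamma_1,\gamma_2\in\pi_1(S)$. Assume $\chi(\PP S)\neq0$, and work over the algebraic closure of $Q$. An irreducible local system on which $\gamma_1$ acts trivially descends to $\PP S$, where its cohomology is non-zero. So its cohomology on $S$ is non-zero, and $\gamma_2$ acts trivially too. The converse holds by symmetry.

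Applied to rank one systems, this gives $\gamma_2=\pm\gamma_1$ in $H_1(S;\Z)/\text{torsion}$. This class is non-zero, because the determinant of a non-zero $\HH^i\F|_S$ has a non-zero weight. Hence each irreducible constituent of $\HH^i\F|_S$ can be twisted by a character of $H_1(S;\Z)/\text{torsion}$ so that $\gamma_1$ acts trivially. Then so does $\gamma_2$, and the assertion follows.
\end{proof}

\subsection{A residue formula}
Let $\Sp_z\F$ be the specialization of $\F$ to the tangent space at $z$ \cite{Ve}. Let $\Sp_\infty\F$ be the nearby cycles at $t=0$ of the family $\F(z/t)$. Both functors preserve perversity and produce conic sheaves, whose stalks at $0$ are $\F_z$ and $R\Gamma(\C^n,\F)$ respectively. For $\F$ over $Q$ define
$$\nu(\F)(z)=-\sum_{S,i}(-1)^i\chi(\PP S)\,w\big(\det(\gamma\mid\HH^i(\Sp_z\F)|_S)\big),$$
where $S$ runs over conic strata of $\C^n\setminus\{0\}$ adapted to $\Sp_z\F$. If $\F$ is conic of weight $p$, then $\nu(\F)(0)=-p\,\chi_\PP(\F)$.

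\begin{lemma}\label{residue}
The function $\nu(\F)$ is constructible, and $\int_{\C^n}\nu(\F)=\nu(\Sp_\infty\F)(0)$. If $\F$ is conic of weight $p$, then
$$\int_{A^j\setminus A^{j-1}}\nu(\F)=-p\int_{A^{j-1}}\chi(\F)\qquad(1\le j\le n-1).$$
\end{lemma}

\begin{proof}
By additivity, let $\F$ be a local system on a smooth variety $S$, extended by zero. Take a smooth compactification $X$ of $S$, with a morphism $\pi\colon X\to\PP^n$ and simple normal crossing boundary $E=\bigcup E_i$. Let $E_i^\circ$ be the part of $E_i$ on no other component, and let $w_i$ be $w$ of the determinant of the monodromy around $E_i$. Then
$$\nu(\F)(z)=-\sum_i w_i\,\chi(E_i^\circ\cap\pi^{-1}(z)).$$
Indeed, both sides vanish on $S$. The right side is unchanged by blowing up a smooth centre contained in $E$ and having normal crossings with it. So for $z\notin S$ we may assume that $\pi^{-1}(z)$ is a divisor, and the formula is then A'Campo's computation of nearby cycles \cite{AC}.

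In the same way $\nu(\Sp_\infty\F)(0)=\sum w_i\chi(E_i^\circ)$, summed over the $E_i$ at infinity; the sign changes because a meridian at infinity runs against the circle action. Now $\sum w_i[E_i]=0$ in $H^2(X)$, since the $w_i$ are the residues of a class in $H^1(S)$. Also $\chi(E_i^\circ)=E_i\cdot c_{\dim X-1}(T_X(-\log E))$. Thus $\sum w_i\chi(E_i^\circ)=0$, which is the first identity.

By Bertini's theorem on $X$, the function $\nu$ commutes with restriction to $A^j$. For $\F$ conic of weight $p$, the first identity on $A^j$ reads $\int_{A^j}\nu(\F)=-p\int_{\PP^{j-1}}\chi(\F)$, with $\PP^{j-1}$ generic. Subtract the same identity for $j-1$.
\end{proof}

\subsection{Lattices}
A \emph{lattice} in a perverse sheaf $\G$ over $Q$ is a torsion-free perverse sheaf $\M$ over $R$ with $\M\otimes Q=\G$. The \emph{index} of two lattices is the function
$$[\M:\M']=\chi(\M/\M'')-\chi(\M'/\M''),$$
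where $\M''$ is a common sublattice and dimensions are taken over $K$. It is the sum of a part at $\lambda=1$ and a part away from $\lambda=1$.

Call a constructible function $h$ \emph{effective} if it is a non-negative combination of functions $\chi(\F)$, with $\F$ perverse over a field. For instance, $[\M:\M']$ is effective if $\M\supset\M'$. Stratified Morse theory for a generic linear function on $A^j$ shows that
\begin{equation}\label{eq:effective}
(-1)^j\int_{A^j\setminus A^{j-1}}h\ \geq0\qquad\text{if $h$ is effective.}
\end{equation}

\begin{remark}\label{order}
{\rm Let $\G=\bigoplus\G_v$ and order the indices. Let $\gr_v\M$ be the image in $\G_v$ of $\M\cap\bigoplus_{u\le v}\G_u$. Then $[\M:\bigoplus\gr_v\M]=0$. If $v$ is exchanged with its predecessor $u$, then $\gr_v\M$ shrinks, $\gr_u\M$ grows by the same index, and the other pieces do not change.}
\end{remark}

\section{Limit sheaves}\label{sec:limit}

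From now on $n\geq3$, the germs $f$ and $g$ have isolated singularities, and $\varphi$ is as in Question \~A1. By finite determinacy we take $f$ and $g$ to be polynomials. Let $L$ be the rank one local system on $\C^*$ with monodromy $\lambda$; we use the same letter for its pull-backs. The local complement of $V(f)$ has first homology $\Z$. So, after replacing $g(z)$ by $\overline{g(\bar z)}$ and $\varphi$ by $\bar\varphi$ if necessary, $\varphi$ identifies $f^*L$ with $g^*L$.

For positive elements of $K$, write $a\asymp b$ if $a/b$ and $b/a$ are bounded, and $a\ll b$ if $a/b$ is infinitesimal. Classes for $\asymp$ are called \emph{orders}. They form the value group of a valuation on $K$ with residue field $\C$, and the standard part of a variety over $K$ is its reduction. As usual, an object is \emph{internal} if it is an ultraproduct.

A \emph{ball} is a pair $(x,s)$, with $x\in K^n$ and $s>0$ both infinitesimal. In it we use the coordinate $z$ and the polynomial $F(z)=f(x+sz)$.

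For a sequence of complexes $\F_k$ on a manifold put
$$\Lim\F=\varinjlim_{J}\prod_{k\in J}\F_k,$$
where $J$ runs over the ultrafilter. The microsupport of $\Lim\F$ lies in the standard part of the microsupports of the $\F_k$ (\cite[Exercise V.7]{KS}; see also \cite{GV}). We write $L_W$ for the extension by zero of $L$ from a locally closed set $W$.

\subsection{Levels}
Let $\iota$ be the inclusion of $\{F\neq0\}$, and put
$$\G_!=\Lim\iota_!L,\qquad\G_*=\Lim R\iota_*L,\qquad\G=\G_!\otimes Q=\G_*\otimes Q.$$
Since $V(f)\setminus\{0\}$ is smooth, $\G_!$ and $\G_*$ agree away from $\lambda=1$, except possibly at the point representing the origin.

An order $a$ is a \emph{level} of the ball if there is a bounded point $z$ at which $|F|\asymp a$ and $dF/F$ is bounded. A \emph{cut} is a positive $c\in K$ whose order is not a level.

\begin{proposition}\label{levels}
There are finitely many levels. The sheaf $\G$ is perverse, $\G_!$ and $\G_*$ are lattices in it, and there is a decomposition $\G=\bigoplus_a\G_a$, indexed by the levels, such that for every cut $c$
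$$\Lim L_{\{|F|>c\}}\otimes Q=\bigoplus_{a>c}\G_a,\qquad
\Lim L_{\{0<|F|<c\}}\otimes Q=\bigoplus_{a<c}\G_a .$$
\end{proposition}

\begin{proof}
For $a>0$ let $P_a$ be the limit of the constant sheaf on the graph $\{u=F(z)/a\}\subset\C^n\times\C^*$. The standard part of the conormal variety of the graph is algebraic. It is isotropic, since near a general point it is a $C^1$ limit of Lagrangian sheets. So $P_a$ is constructible \cite[Theorem 8.5.5]{KS}; its ranks are finite by uniform bounds on Betti numbers. Its Morse groups at general covectors are those of holomorphic functions with isolated critical points on the smooth graph. Hence $P_a$ is perverse.

Let $j_0$ and $j_\infty$ add the divisors $u=0$ and $u=\infty$, and let $\pi\colon\C^n\times\PP^1\to\C^n$ be the projection. Put
\begin{equation}\label{eq:mellin}
\A_a^+=R\pi_*Rj_{\infty*}\,j_{0!}(P_a\otimes L),\qquad
\A_a^-=R\pi_*\,j_{\infty!}Rj_{0*}(P_a\otimes L).
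\end{equation}
Each is both a direct image and a direct image with proper supports under an affine map. By Artin's theorem, these transforms preserve perversity over every residue field of $R$ (compare \cite{GL}). So $\A_a^\pm$ are lattices. Over $Q$ all the extensions agree, since the local monodromies of $P_a$ have eigenvalues in $K$. Let $\G_a$ be the common result.

If $a$ is not a level, the microsupport shows that $P_a$ is locally constant along $\C^*$. Then $\A_a^\pm=0$, and $\Lim L_{\{|F|=a\}}$ is torsion. If $a$ is a level, the standard part of $\{(z,dF/F,F/a)\}$ has an $n$-dimensional component with $u\ne0$. On it $du=u\,\xi\,dz$, where $\xi$ is the second coordinate. So it projects to an $n$-dimensional component of the standard part of the graph of $dF/F$. A generic affine subspace of codimension $n$ therefore meets that graph at a point of each level, and the levels are finite in number.

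Let $\bar B$ be a closed standard ball, of radius $\varepsilon$. Apply Hardt's triviality theorem \cite{Hd} to the distance from its centre and to $|F|/a$. The bifurcation set has dimension at most one, and so has its standard part. Hence, for generic standard $\varepsilon$ and $t$,
$$H^*_c\big(\bar B\cap\{ta<|F|\le a/t\},L\big)=H_c^*\big(\bar B\times\{t<|u|\le1/t\},P_a\otimes L\big).$$
For small $t$ the right side is $H^*(\bar B,\A_a^+)$.

For fixed $\bar B$, the map $|F|$ has finitely many bifurcation values. Their orders lie in a countable group which depends only on $F$, so $\varepsilon$ can be taken generic for all of them. Thus the cohomology between two cuts is built from finitely many groups $H^*(\bar B,\A_a^+)$, and only levels contribute. Letting $t\to0$ and comparing stalks, we get
$$\Lim L_{\{c<|F|\le c'\}}=\A_a^+,\qquad\text{and likewise}\qquad\Lim L_{\{c\le|F|<c'\}}=\A_a^-,$$
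when $a$ is the only level between the cuts $c$ and $c'$. For the same reason, the region below all levels contributes nothing to $\G_!$ or to $\G_*$.

So $\G_!$ is filtered by the $\A_a^+$, the highest level being a subobject, and $\G_*$ is filtered by the $\A_a^-$, the lowest level being a subobject. Over $Q$ the two filtrations are opposite, because $\Lim L_{\{|F|=c\}}$ is torsion.
\end{proof}

In the notation of Remark \ref{order}, the proof shows that
\begin{equation}\label{eq:graded}
\begin{aligned}
\A_a^+&=\gr_a\G_!\quad\text{for the decreasing order of the levels},\\
\A_a^-&=\gr_a\G_*\quad\text{for the increasing order}.
\end{aligned}
\end{equation}

The standard part $\psi$ of $z\mapsto(\varphi(x+sz)-\varphi(x))/s$ is a bi-Lipschitz homeomorphism of $\C^n$. It carries $\G_!$ and $\G_*$ to the corresponding sheaves for $g$ in the ball $(\varphi(x),s)$, and we identify the two sides through $\psi$. Thus $\G$ has a second decomposition, indexed by the levels $b$ of $g$, with lattices $\B_b^\pm$. We denote the projectors of the two decompositions by $e_a$ and $e'_b$. All subquotients of $\G_!$ and $\G_*$ are constructible on both sides, and all statements below are symmetric in $f$ and $g$.

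\subsection{Change of scale}

\begin{proposition}\label{scale}
Fix $x$. There is a finite set of \emph{special} orders, which may be enlarged at will, with the following properties. On each complementary interval $I$ the levels of $f$ and of $g$ are monomials $cs^p$, where $p\in\Q$ is called the \emph{slope}. Moreover, for some $s\in I$, the ball $(x,s)$ satisfies:
\begin{enumerate}
\item If $a$ has slope $p$, then $\A_a^\pm$ are conic and $\G_a$ has weight $p$. If $p>0$, the stalk of $\A_a^+$ and the costalk of $\A_a^-$ at $0$ vanish. If $p<0$, the same holds with the signs exchanged. If $p=0$, the cohomology of $\A_a^\pm$ at $0$, and on the unit sphere of a generic linear subspace, is torsion-free.
\item Let $s_0$ be the upper end of $I$ and $\Sp=\Sp_0$, or the lower end and $\Sp=\Sp_\infty$. Then $\Sp$ takes the sheaves $\G_!\subset\G_*$ of $(x,s_0)$ to those of $(x,s)$. It takes $e_{a_0}$ to the sum of the $e_a$ with $a(s_0)\asymp a_0$, and similarly for $e'_{b_0}$.
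\end{enumerate}
\end{proposition}

We call such a ball an \emph{annulus}, and the balls $(x,s_0)$ its \emph{ends}.

\begin{proof}
By quantifier elimination for algebraically closed valued fields, outside finitely many orders of $s$ the levels are distinct monomials, and the standard part of the conormal variety of $V(F)$ is constant on each interval.

Let $K_0\subset K$ be an algebraically closed field, countably generated over $\C$, which contains the coordinates of $x$ and $\varphi(x)$ and the constants $c$. Its orders form a countable set, so we can choose $s\in I$ with an order outside it. Let $p=\alpha/\beta$ and $\tau\in\C^*$. The substitution $s^{1/\beta}\mapsto\tau s^{1/\beta}$ is an automorphism of the valued field $K_0(s^{1/\beta})$, trivial on the residue field. So our bound for the microsupport of $P_a$ is invariant under
$$(z,u)\mapsto(\tau^\beta z,\tau^\alpha u),$$
and $P_a$ is locally constant on the orbits of this action. This gives the weight.

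If $p>0$, the action contracts $\C^n\times\C$ to the origin. Hence
$$(\A_a^+)_0=R\Gamma\big(\C^n\times\C,\,j_{0!}(P_a\otimes L)\big)=0 .$$
The other three vanishing statements follow by duality and by inverting $u$. If $p=0$, then $P_a$ is conic in $z$, so \eqref{eq:mellin} commutes with restriction to $0$ and to the stated spheres. The groups in question are then transforms of constructible complexes on $\C^*$. These have torsion-free cohomology, because the transform of a perverse sheaf on $\C^*$ is a free module in a single degree. This proves (1).

For $s\in I$, the microsupports of $\G_!$, $\G_*$ and their subquotients lie in one fixed Lagrangian set. Triangulate the unit ball compatibly with it, and with the specializations of the sheaves at the ends. A sheaf adapted to the triangulation is determined by the diagram of its sections over slightly shrunk closed stars $U$.

Apply Hardt's theorem to the pairs $(U,U\cap V(F))$, with $s$ and the amount of shrinking as parameters. After adding finitely many special orders, these pairs form a trivial family over $I$, and they compute $\G_!$ and $\G_*$. The trivialization extends to $s=ts_0$, for standard $t$ small at the upper end and large at the lower end. There the diagram is that of $\Sp\G_!$ and $\Sp\G_*$. This gives the isomorphisms in (2).

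It remains to see that the projectors do not move. A perverse subsheaf of $\G$ is determined by its Morse groups, which are cohomology groups of finitely many pairs of semialgebraic sets. Include in the trivialization two nested versions $U_2\Subset U_1$ of each pair. Let $c(s)$ be a monomial which is a cut for $g$ on an internal interval of values of $s$. Consider the image of
$$H^*\big(U_1,L_{\{|g\circ\varphi|>c(s)\}}\big)\otimes Q\longrightarrow H^*(U_2,\iota_!L)\otimes Q .$$
It is an internal family of subspaces, and it equals the Morse group of $\sum_{b>c(s)}e'_b\G$. The latter does not change when $s$ is multiplied by a number infinitely close to $1$. So the family is locally constant and, being internal, it is constant. The same holds for the opposite inequality, and for $f$.

Geometric means of consecutive levels are cuts throughout $I$, so the projectors are constant on $I$. A constant cut for $(x,s_0)$ remains a cut on a part of $I$ adjacent to $s_0$, and this gives the comparison with the end.
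\end{proof}

\subsection{A descent principle}
By Mostowski's theorem \cite{Mo,Pa}, there is a stratification $\{0\}=S_0\subset\dots\subset S_{n-1}=V(f)\subset S_n=\C^n$ by complex analytic germs, with $\dim S_j\le j$, which has the following property. For $j\ge1$ and $y\in S_j\setminus S_{j-1}$, each unit vector in $T_yS_j$ extends to a vector field tangent to all the strata, with Lipschitz constant at most $C/\mathrm{dist}(y,S_{j-1})$.

Suppose that $\mathrm{dist}(x,S_{j-1})\gg s$ and that $S_j$ has a point $y$ with bounded coordinate $z$. Let $\Lambda$ be the standard part of $T_yS_j$. In the coordinate $z$, the vector fields above have infinitesimal Lipschitz constants. Their flows straighten all the strata into cylinders along $\Lambda$, by a map whose difference from the identity has infinitesimal Lipschitz constant. Consequently:
\begin{itemize}
\item $\G_!$, $\G_*$ and their subquotients are constant along $\Lambda$, in this ball and in all balls inside it;
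\item $S_j$ consists there of finitely many \emph{sheets}, which are graphs over $\Lambda$ of infinitesimal slope.
\end{itemize}
If $S_j$ has no bounded point, the same applies with a larger $j$.

\begin{lemma}\label{descent}
Attach to each ball a constructible set $E\subset\C^n$, compatibly with changes of centre. Suppose that $E$ is invariant under each linear subspace along which $\G_!$ and $\G_*$ are constant, and that it is a cone for annuli. Assume the following for each annulus with $x\neq0$ whose sheaves are constant along a subspace $\Lambda$.
\begin{enumerate}[label={\rm(D\arabic*)},start=0]
\item If its interval is the lowest one, then $E=\emptyset$.
\item If the set $E$ of its upper end contains $0$ and is smooth there of dimension $\dim\Lambda$, then $E\neq\emptyset$.
\item If $E=\Lambda$, then the set $E$ of its lower end is non-empty.
\end{enumerate}
Then, in every ball, $E$ contains at most the point representing the origin.
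\end{lemma}

\begin{proof}
Otherwise, let $j$ be the largest dimension of a set $E$ at some other point. By (D1), a $j$-dimensional smooth point of $E$ lies in the standard part of $S_j$: if not, the annulus below it would have a non-empty $E$ invariant along $j+1$ dimensions.

Applying (D1) at a general such point, we find balls with $\mathrm{dist}(x,S_{j-1})\gg s$ and $E\neq\emptyset$. In these balls $E$ is a finite union of translates of $\Lambda$. Choose one which meets the fewest sheets of $S_j$, and centre it on a sheet lying over $E$.

By (D1) and (D2), $E$ is non-empty at the next special order below. There it contains the centre, since otherwise an annulus at a point of $E$ would meet fewer sheets. Repeating this, we reach the lowest interval, contrary to (D0).
\end{proof}

In the lowest interval, $F$ is, up to a scalar, infinitely close to a non-zero constant or to a linear form, and there is a single level. So (D0) will be immediate in each application.

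\section{Bi-Lipschitz invariance of the multiplicity}\label{sec:main}

\subsection{The conservation law}
The next two propositions hold in every ball, outside the point representing the origin.

\begin{proposition}\label{split}
The projectors $e_a$ and $e'_b$ commute. Each $e'_b$ preserves the lattices $\A_a^\pm$, and each $e_a$ preserves the lattices $\B_b^\pm$.
\end{proposition}

\begin{proof}
First apply Lemma \ref{descent} to the union of the supports of the commutators. Condition (D1) follows from Proposition \ref{scale}(2). In an annulus, each projector is the product of a projector coming from the lower end and a projector onto one weight. The latter commutes with all morphisms, which gives (D2).

By symmetry it remains to treat $\M=\A_a^\pm$. Let the \emph{defect} be the image of $e'_b\colon\M\to(\M\otimes Q)/\M$, and let $E$ be the union of the supports of the defects. We use the following observation. If $\M$ has zero stalks along $\Lambda$, it has no non-zero quotient supported on $\Lambda$. If it has zero costalks along $\Lambda$, then $(\M\otimes Q)/\M$ has no non-zero subobject supported on $\Lambda$.

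\smallskip
\noindent{\it Proof of {\rm(D1)}.} Suppose that the annulus has no defect. A defect of the upper end specializes to a defect of $\Sp_0\M$. Its support is a $\Lambda$-invariant cone of dimension at most $\dim\Lambda$, so it lies in $\Lambda$.

Below the upper end, the higher levels are those of smaller slope. So, by \eqref{eq:graded} and Proposition \ref{scale}, there is a filtration $\M_1\subset\M_2\subset\Sp_0\M$ such that $\M_1$ has zero costalks along $\Lambda$, the quotient $\Sp_0\M/\M_2$ has zero stalks along $\Lambda$, and $\M_2/\M_1$ is the lattice of slope $0$. By the observation, the defect is the image of $\M_2$. The projector preserves $\M_2/\M_1$, so this image lies in $(\M_1\otimes Q)/\M_1$. Hence it is zero, and the original defect vanishes near $0$.

\smallskip
\noindent{\it Proof of {\rm(D2)}.} Suppose that $E=\Lambda$ and that the lower end has no defect. By the observation, a lattice $\M$ of non-zero slope has no defect. Let $\M$ have slope $0$. The projectors coming from the lower end preserve $\M$. So we need only consider the projector $\varpi$ onto a weight $q\neq0$ for the circle action of $g$.

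Outside $\Lambda$, the sheaf $\varpi\M$ is a direct summand of $\M$. Its cohomology on the unit sphere of a generic complement of $\Lambda$ is therefore torsion-free. It is also torsion, because $\varpi\G$ has zero stalk and costalk at $0$. So it vanishes, and the two extensions ($!$ and $*$) of $\varpi\M$ across $\Lambda$ agree. The adjunction maps then make this extension a direct summand of $\M$, with projector $\varpi$. Thus there is no defect, a contradiction.
\end{proof}

For a pair of levels $v=(a,b)$ put
$$\G_v=e_ae'_b\G,\qquad\A_v^\pm=e'_b\A_a^\pm,\qquad\B_v^\pm=e_a\B_b^\pm,$$
$$D^f_v=[\A_v^-:\A_v^+],\qquad D^g_v=[\B_v^-:\B_v^+].$$
Let $\widetilde D^f_v$ and $\widetilde D^g_v$ be the parts of these indices away from $\lambda=1$.

\begin{proposition}\label{law}
\leavevmode
\begin{enumerate}
\item $D^f_v=\nu(\G_v)$, with $\nu$ computed on the side of $f$. The same holds for $g$.
\item For every order $c$, \ $\sum_{b/a\asymp c}\big(\widetilde D^f_v+\widetilde D^g_v\big)=0$.
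\end{enumerate}
\end{proposition}

\begin{proof}
Consider an annulus and a pair $v$ with slopes $(p,q)$. If $p\neq0$, one of the lattices $\A_v^\pm$ has zero stalk at $0$, and the stalk of the other is its cohomology on $\C^n\setminus\{0\}$. Projecting to $\PP^{n-1}$ gives
\begin{equation}\label{eq:flux}
D^f_v(0)=-\sgn(p)\sum_{S,i}(-1)^i\chi(\PP S)\,\dim_K R/\big(\det(1-\gamma\mid\HH^i\G_v|_S)\big),
\end{equation}
and the same formula holds for the parts away from $\lambda=1$. The dimension in \eqref{eq:flux} is $|p|$ times the rank, so $D^f_v(0)=-p\,\chi_\PP(\G_v)$. If $p=0\ne q$, the stalks of $\A_v^\pm$ at $0$ are torsion-free and vanish over $Q$, so $D^f_v(0)=\widetilde D^f_v(0)=0$.

It follows that
\begin{align}
D^f_v(0)&=\nu(\G_v)(0)&&\text{unless }p=q=0,\label{eq:one}\\
\widetilde D^f_v(0)+\widetilde D^g_v(0)&=0&&\text{unless }p=q.\label{eq:two}
\end{align}
To get \eqref{eq:two}, use Lemma \ref{rigid}. If $q\neq\pm p$, no stratum contributes to \eqref{eq:flux} on either side. If $q=-p\ne0$, the determinants on the two sides differ by units, and the signs are opposite.

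Now let $v_0$ be a pair of levels at an end $s_0$. By Proposition \ref{scale}(2) and Remark \ref{order}, the sum of $D^f_v(0)$ over the pairs with $v(s_0)=v_0$ is
$$D^f_{v_0}(0)\ \text{ at the upper end},\qquad\int_{\C^n}D^f_{v_0}\ \text{ at the lower end}.$$
The same holds for $\widetilde D^f$ and $\widetilde D^g$, and also for $\nu$, by Lemma \ref{residue}. The integrals of indices are Euler characteristics of global cohomology, so they may be computed on either side of $\psi$.

For the difference of the two sides of (1), only pairs $v$ which do not depend on $s$ contribute to these sums, by \eqref{eq:one}. For the function in (2), only pairs whose ratio $b/a$ does not depend on $s$ contribute, by \eqref{eq:two}. So in both cases three numbers coincide: the value at $0$ at the upper end, the value at $0$ in the annulus, and the integral at the lower end.

This gives (D1) and (D2) for the set where one of the identities fails. For a linear form, $D^f_v$ and $\nu(\G_v)$ both equal $-1$ on the hyperplane and $0$ elsewhere, and $\widetilde D^f_v=0$. So (D0) holds as well, and Lemma \ref{descent} applies.
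\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\varphi\colon(\C^n,V(f),0)\to(\C^n,V(g),0)$ be a bi-Lipschitz homeomorphism. If one of the two hypersurfaces has an isolated singularity of multiplicity at least $2n-1$, then $m(V(f),0)=m(V(g),0)$.
\end{theorem}

\begin{proof}
The case $n\le2$ is classical. By \cite{Sa1} both singularities are isolated, so we are in the setting of Section \ref{sec:limit}. Suppose that the multiplicities $d$ of $f$ and $m$ of $g$ differ, say $d<m$. Then $m\geq2n-1$.

Take an annulus with centre $x=0$ and work on $\C^n\setminus\{0\}$. The pairs of levels are $v=(s^{p},s^{q})$, with $p\geq d$ and $q\geq m$. The pair $(s^d,s^m)$ has generic rank one, and the others have generic rank zero. Put
$$U=\{v:\ q-p\geq m-d\},\qquad\G_U=\bigoplus_{v\in U}\G_v .$$
For $v\in U$ we have $0<p<q$, so Lemma \ref{rigid} gives
\begin{equation}\label{eq:zero}
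\chi_\PP(\G_U)=0 .
\end{equation}
We shall contradict this, computing on the side of $g$.

\bigskip
\noindent{\tt Claim 1.} {\it The function $-\sum_{v\in U}\widetilde D^g_v$ is effective.}

\medskip
\noindent{\it Proof of Claim 1.} Away from $\lambda=1$ we have $\G_!=\G_*$; call this lattice $\M$. Order the pairs by decreasing $a$, breaking ties by decreasing $b$. By \eqref{eq:graded} and Proposition \ref{split}, $\gr_v\M=\A_v^+$. If we order them by decreasing $b$, breaking ties by decreasing $a$, then $\gr_v\M=\B_v^+$. The reversed orders give $\A_v^-$ and $\B_v^-$.

Suppose that $v\in U$ and $u\notin U$ are ordered differently by the first two orders. The ratio $b/a$ is smaller for $v$, so $v$ has the larger $a$ and the smaller $b$. Hence we can pass from the first order to the second by exchanges of neighbours in which no element of $U$ moves ahead of an element outside $U$. By Remark \ref{order}, $\sum_U[\B_v^+:\A_v^+]$ is effective. For the reversed orders, $\sum_U[\A_v^-:\B_v^-]$ is effective. Adding, we see that $\sum_U(\widetilde D^f_v-\widetilde D^g_v)$ is effective.

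Membership in $U$ depends only on $b/a$. So Proposition \ref{law}(2) gives $\sum_U(\widetilde D^f_v+\widetilde D^g_v)=0$, and the claim follows.

\bigskip
\noindent{\tt Claim 2.} {\it The function $(n-1)\chi(\G_v)-(D^g_v-\widetilde D^g_v)$ is effective for every $v$.}

\medskip
\noindent{\it Proof of Claim 2.} Localize at $\lambda=1$. Since $[\B_v^+:(\lambda-1)\B_v^+]=\chi(\G_v)$, it is enough to prove that $(\lambda-1)^{n-1}\B_b^-\subset\B_b^+$. Take cuts $c=s^r$ and $c'$ just below and just above $b$, with $r$ generic. Both lattices map to $\Lim L_{\{c\le|g|\le c'\}}$, and the cone of the map from $\B_b^+$ is $\mathcal W=\Lim L_{\{|g|=c\}}$. So we must show that $(\lambda-1)^{n-1}$ kills $\mathcal W$ locally.

Work near a point where the first coordinate $x_1$ is non-zero. Then $\mathcal W$ is the direct image of the corresponding limit on a log resolution of $g$ and of the maximal ideal. At a point of the exceptional divisor, $x_1$ and $g$ are monomials $y^k$ and $y^l$, up to units. If $k$ and $l$ are proportional, the set $\{|x_1|\asymp s,\ |g|=s^r\}$ is empty near this point.

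Otherwise the units can be absorbed in the coordinates. The stalk is then the cohomology of $L$ on a union of real tori of dimension at most $n-1$, on which $g$ is not null-homotopic. It lies in degrees $1,\dots,n-1$, and it is killed by $\lambda^N-1$ for some $N>0$, hence by $\lambda-1$ after localization. A complex with at most $n-1$ non-zero cohomology sheaves, each killed by $\lambda-1$, is killed by $(\lambda-1)^{n-1}$. This proves the claim.

\bigskip
By the two claims and Proposition \ref{law}(1),
\begin{equation}\label{eq:key}
(n-1)\,\chi(\G_U)-\nu(\G_U)\quad\text{is effective.}
\end{equation}

For $1\le j\le n$ put
$$k_j(v)=(-1)^{j-1}\int_{A^{j-1}}\chi(\G_v),\qquad k_j=\sum_{v\in U}k_j(v).$$
Then $k_1=1$. Also $k_j(v)\geq0$. Indeed, the restriction of $\G_v$ to a generic linear subspace of dimension $j$ has non-zero weight, so its extension by zero across the origin is perverse after the shift $[j]$. The number $k_j(v)$ is the dimension of its vanishing cycles at $0$ for a generic linear form.

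Apply \eqref{eq:effective} to \eqref{eq:key}, and use Lemma \ref{residue}. Writing $q_v$ for the second slope of $v$, we obtain
$$m\,k_j\le\sum_{v\in U}q_v\,k_j(v)\le(n-1)(k_j+k_{j+1})\qquad(1\le j\le n-1).$$
Since $m>2(n-1)$, this gives $1=k_1<k_2<\dots<k_n$. Decomposing $\PP^{n-1}$ into generic affine cells, we conclude that
$$\chi_\PP(\G_U)=\sum_{j=1}^n(-1)^{j-1}k_j\neq0 .$$
This contradicts \eqref{eq:zero}.
\end{proof}

\begin{remark}
{\rm Together with \cite{Sa1,Sa2,FJS}, the theorem shows that a negative answer to Question \~A1 for isolated singularities would require $n\geq5$, with both multiplicities between $3$ and $2n-2$.}
\end{remark}

\end{document}
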